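# The Hausdorff dimension of the graph of a Hadamard lacunary series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension of the graph of every Hadamard lacunary trigonometric series whose coefficients decay like some power of the frequency. It equals the lower box dimension and is given by an explicit formula. The frequencies, amplitudes and phases are otherwise arbitrary.

## 1. Introduction

Let
$$W(x)=\sum_{j\ge1}a_j\cos(b_jx+\theta_j),\qquad a_j\ne0,\quad b_1>0,\quad b_{j+1}/b_j\ge q>1,\tag{1}$$
with real $a_j,b_j,\theta_j$. Put
$$N(r)=\Big(\sum_j a_j^2\min(1,b_jr)^2\Big)^{1/2},\qquad \alpha=\limsup_{r\to0}\frac{\log N(r)}{\log r}.$$

**Theorem 1.** Suppose that $|a_j|=O(b_j^{-\beta})$ for some $\beta>0$. Then the graph $\Gamma$ of $W$ over any nondegenerate compact interval satisfies
$$\dim_H\Gamma=\underline{\dim}_B\Gamma=2-\alpha .$$

**Corollary.** Suppose that $\log b_{j+1}/\log b_j\to1$ and $|a_j|=b_j^{-\gamma+o(1)}$ with $0<\gamma<1$. Then $\dim_H\Gamma=2-\gamma$ for every choice of phases.

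Indeed, these hypotheses give $N(r)=r^{\gamma+o(1)}$. For the upper bound sum two geometric series, and for the lower bound keep the first term with $b_j\ge1/r$.

### Previous results

The exact dimension of a deterministic series (1) was known in two regimes.

**Geometric series: $b_j=b^j$, $a_j=\lambda^j$.** Here the formula is Mandelbrot's conjecture on the Weierstrass function.

- Mauldin and Williams [MW] proved it up to an error $O(1/\log b)$. Hunt [Hu] proved it for almost all phases.
- For integer $b$ and zero phases, Barański, Bárány and Romanowska [BBR] proved it for a range of $\lambda$, and Shen [Sh] for all $\lambda\in(1/b,1)$.
- For integer $b$, Ren and Shen [RS] replaced the cosine by an analytic periodic function. Li, Pan, Tong and Xu [LPTX] allowed $C^r$ functions with $r>1$.
- For real $b$, Iuzhakov proved the cosine case with arbitrary phases, as reported in [Li, §1]. Liu [Li] treated analytic periodic functions with zero phases.

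**Rapidly growing frequencies: $b_{j+1}/b_j\to\infty$, $a_{j+1}/a_j\to0$.** After Besicovitch and Ursell [BU] and Carvalho [Ca], Barański [Ba] computed the dimension in this case and showed that $\dim_H=\underline{\dim}_B$.

### What is new

Theorem 1 needs neither exact scaling nor large gaps. For example, it covers $\sum b_j^{-\gamma}\cos(b_jx+\theta_j)$ when $b_j=2^j+3^j$, when $b_j=\binom{2j}{j}$, and whenever the ratios $b_{j+1}/b_j$ vary arbitrarily in $[2,3]$. It also covers irregular amplitudes. It contains the cosine case of both regimes above, subject to the decay assumption.

We do not treat general periodic functions in place of the cosine. We also make no claim about exact dimensionality of the lift of Lebesgue measure to the graph.

### Method

We adapt the scheme of Pyörälä [Py]. It uses the local entropy averages of Hochman and Shmerkin [HS] to pass to magnifications, and then splits entropy along fibres to reach a convolution on the line. In [Py] the magnifications are controlled by an ergodic flow. We have no flow, and work instead with a polynomial $f$ that loses as much entropy as possible.

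The convolution comes from writing $f(\cdot+\tau)=f+g_\tau$. If $g_\tau$ is smoother than $f$ over a range of scales, it has positive entropy on the fibres of $f$. Hochman's inverse theorem [Ho] then gives $f(\cdot+\tau)$ more entropy than $f$, which is impossible for a translate (§6). A covering argument shows that such a $\tau$ nevertheless exists (§7).

The inverse theorem was applied to graphs in [BHR, RS]. Its use to compare two nearby projections follows Orponen [Or] and Wu [Wu]. For algebraic bases, Liu [Li] makes a related comparison using translations supplied by Galois conjugates.

## 2. Preliminaries

Fix $q>1$. Logarithms have base 2. Before §8, $C$ denotes constants depending only on $q$.

### Polynomials

Let $\mathcal P$ be the set of finite sums $f(x)=\operatorname{Re}\sum c_je^{ib_jx}$ with $b_1\ge1$ and $b_{j+1}\ge qb_j$. For $f\neq0$ put
$$\|f\|^2=\sum|c_j|^2,\qquad N_f(r)^2=\sum|c_j|^2\min(1,b_jr)^2,$$
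$$u_f(k)=-\log N_f(2^{-k}),\qquad v_f(k)=k-u_f(k).$$
Both $u_f$ and $v_f$ are nondecreasing, so both are 1-Lipschitz. We often omit the subscript.

Let $X$ be uniform on $[0,1)$. We use two classical facts.

**(M1)** $\mathbb E f(X)^2\le C\|f\|^2$.

**(M2)** There are $R_0\ge1$ and $c_0\in(0,1)$ with the following property. If $J$ is an interval and all frequencies of $f$ are at least $R_0/|J|$, then $|f|\ge c_0\|f\|$ on a subset of $J$ of measure at least $c_0|J|$.

To see these, let $\xi,\xi'$ range over $\{\pm b_j\}$. Since $\sum_{\xi\ne\xi'}|\xi-\xi'|^{-2}\le Cb_1^{-2}$, the mean of $f^2$ on $J$ is $\|f\|^2(\frac12+O(1/(b_1|J|)))$. An interval of length $b_1$ contains at most $C$ of the nonzero sums $\xi+\xi'$, counted with multiplicity. The large sieve inequality therefore bounds the mean of $f^4$ on $J$ by $C\|f\|^4$ when $b_1|J|\ge1$. The Paley–Zygmund inequality gives (M2).

### Entropy and information

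For a real random variable $Y$ and $s\in\mathbb R$, write $Y_s=\lfloor 2^{\lfloor s\rfloor}Y\rfloor$. An integer variable with bounded second moment has bounded entropy. Hence
$$\mathbb E|Y-Y'|^2=O(4^{-s})\quad\Longrightarrow\quad H(Y_s\mid Y'_s)=O(1).\tag{2}$$
Let $Y=f(X)$. Since $\|f(\cdot+t)-f\|\le2N_f(|t|)$, (M1) and (2) give
$$\mathbb E\,|Y-\mathbb E[Y\mid X_k]|^2\le C4^{-u(k)},\qquad H(Y_{u(k)}\mid X_k)\le C.\tag{3}$$

For discrete $U,V$, let $\iota(U\mid V)$ be the random variable $-\log\mathbb P(U=a\mid V=b)$ evaluated at $(a,b)=(U,V)$. Its mean is $H(U\mid V)$, and it satisfies the chain rule pointwise. We need three further properties.

- **(I1)** $\mathbb E|\iota(U\mid V)-\iota(U'\mid V)|\le H(U\mid U',V)+H(U'\mid U,V)$.
- **(I2)** $\mathbb E(\iota(U\mid V,V')-\iota(U\mid V))_+\le1$.
- **(I3)** If $U$ takes at most $2^a$ values given $V$, then $\mathbb E(\iota(U\mid V)-a)_+\le1$.

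The first follows from the chain rule. In the other two, the variable $T$ in parentheses satisfies $\mathbb E2^T\le1$, and $T_+\le2^T$.

For integers $0\le k\le l$ define
$$\iota_f(k,l)=\iota(Y_{u(l)}\mid X_k),\qquad e_f(k,l)=\mathbb E\,\iota_f(k,l),\qquad d_f(k,l)=u(l)-u(k)-e_f(k,l).$$
We call $d_f$ the *deficit*. From (3), (I2), (I3) and the chain rule,
$$\mathbb E\big(\iota(Y_s\mid X_k)-(s-u(k))\big)_+\le C\qquad(s\ge u(k)),\tag{4}$$
$$\mathbb E\big(\iota_f(k,l)-\iota(Y_{u(l)}\mid Y_{u(k)},X_h)\big)_+\le C\qquad(h\le k).\tag{5}$$
By (4), $-C\le d_f(k,l)\le l-k$. By (5),
$$d_f(h,l)\le d_f(h,k)+d_f(k,l)+C\qquad(h\le k\le l).\tag{6}$$
This is the local entropy averages inequality in our setting.

Put $D(n)=\sup_{f,k}d_f(k,k+n)$, over nonzero $f\in\mathcal P$ and $k\ge0$. Then $D+C$ is subadditive, so the limit
$$p=\lim_{n\to\infty}D(n)/n\in[0,1]$$
exists. The main work is to prove the following.

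**Theorem 2.** We have $p=0$. Equivalently, for every $\varepsilon>0$ there is $C_{q,\varepsilon}$ such that, for all nonzero $f\in\mathcal P$ and all integers $0\le k\le l$,
$$H\big(f(X)_{u_f(l)}\mid X_k\big)\ge u_f(l)-u_f(k)-\varepsilon(l-k)-C_{q,\varepsilon}.$$

## 3. Anti-concentration

The next lemma is a uniform version of Zygmund's uniqueness theorem. For integer frequencies, Nazarov [Na] proved a quantitative form. We need real frequencies, so we give a proof.

**Lemma 3.** For every $\varepsilon>0$ there is $\delta>0$ such that $\mathbb P(|f(X)|\le\delta\|f\|)\le\varepsilon$ for all nonzero $f\in\mathcal P$.

*Proof.* Otherwise there are $f_n\in\mathcal P$ of norm one such that the laws of $|f_n(X)|$ converge to a law with an atom of mass $a>0$ at $0$. Choose $\delta_n\to0$ so that $E_n=\{x\in[0,1]:|f_n(x)|\le\delta_n\}$ has measure tending to $a$. Write $N_n=N_{f_n}$. Throughout, $n$ is large in terms of all other parameters.

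*Almost invariance.* For every $\eta>0$ there is $\rho(\eta)\in(0,1)$ such that
$$t>0,\ N_n(t)\le\rho(\eta)\quad\Longrightarrow\quad|E_n\setminus(E_n-t)|\le\eta.\tag{7}$$
Indeed, choose $\delta$ with $\mathbb P(\delta_n<|f_n(X)|\le2\delta)\le\eta/2$ for large $n$. Outside a set of measure $\eta/2$, a point $x\in E_n\setminus(E_n-t)$ satisfies $x+t>1$ or $|f_n(x+t)-f_n(x)|\ge\delta$. These alternatives have measure at most $t\le\rho$ and $C\rho^2/\delta^2$ respectively.

Put $\eta_0=c_0a/4$ and $\rho_0=\rho(\eta_0)$. Choose $r_n$ with $N_n(r_n)=\rho_0$. Given an integer $L$ and $t>0$ with $N_n(t)\le\rho(\eta_0/L)$, let $P$ be the $L$-th finite difference of $f_n$ with step $t$. Its coefficients are $c_j(e^{ib_jt}-1)^L$. The set $E'=\bigcap_{i=0}^L(E_n-it)$ satisfies
$$|E_n\setminus E'|\le\eta_0,\qquad |P|\le2^L\delta_n\ \text{ on }E'.\tag{8}$$

Pass to a subsequence along which the probability measures $\sum_j|c_j|^2\delta_{b_jr_n}$ converge on $[0,\infty]$ to a measure $\lambda$. Since $\int\min(1,y)^2d\lambda=\rho_0^2$, it is not concentrated at $0$.

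*Case 1: the largest point $y_*$ of $\operatorname{supp}\lambda$ is finite.* By lacunarity, $y_*$ is an atom arising from a single frequency, and the rest of the support lies in $[0,y_*/q]$. Given $L$, choose $\sigma>0$ so small that $\sigma y_*<\rho(\eta_0/L)$ and
$$|e^{i\sigma y}-1|\le q^{-1/2}|e^{i\sigma y_*}-1|\qquad(0\le y\le y_*/q).$$
Then $t=\sigma r_n$ is admissible in (8). We have $P=A_n\cos(bx+\theta)+P_1$, where $b\ge1$, $A_n$ has a positive limit, and
$$\limsup_n\|P_1\|/A_n\le q^{-L/2}\lambda(\{y_*\})^{-1/2}.$$
Fix $\delta'$ such that $\mathbb P(|\cos(bX+\theta)|\le2\delta')\le a/8$ for all $b\ge1$ and all $\theta$. For large $L$, (M1) gives $\mathbb P(|P(X)|\le\delta'A_n)\le a/4$. This contradicts (8), because $|E'|>a/2$.

*Case 2: $\infty\in\operatorname{supp}\lambda$.* Then $T^2:=\lambda((4R_0,\infty])>0$. Given $L$, choose $r'$ with
$$N_n(r')=\rho':=\min\{\rho(\eta_0/L),\ \rho_0/(8R_0)\}.$$
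Then $r'<r_n/(4R_0)$. The mean of $|e^{ibt}-1|^2$ over $t\in[0,r']$ is at least $\frac14\min(1,br')^2$. By Jensen's inequality, some $t\in(0,r']$ gives $\|P\|^2\ge4^{-L}\sum|c_j|^2\min(1,b_jr')^{2L}$. Consequently
$$\|P\|\ge(\rho'/2)^L\qquad\text{and}\qquad\|P\|\ge\tfrac T2(2R_0r'/r_n)^L.$$
The coefficients of $P$ at frequencies below $R_0/r_n$ have absolute sum at most $C(R_0r'/r_n)^L$. For large $L$ this is at most $c_0\|P\|/4$. By (8), the remaining part $P_2$ of $P$ satisfies $|P_2|<c_0\|P_2\|$ on $E'$.

On the other hand, (7) and (8) give $|E_n\setminus(E'-t')|\le2\eta_0$ for $0<t'\le r_n$. Averaging over $t'$, we find $x\in E_n$ such that $E'$ fills a proportion at least $1-2\eta_0/|E_n|>1-c_0$ of $[x,x+r_n]$. This contradicts (M2). ∎

## 4. Linear scales and concentration

**Lemma 4.** For every $\varepsilon>0$ and all sufficiently large $m$ there is $\eta>0$ such that
$$k\ge m,\quad v_f(k+m)-v_f(k-m)\le\eta\quad\Longrightarrow\quad d_f(k,k+m)\le\varepsilon m.$$
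Consequently, for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$d_f(k,l)\le\varepsilon(l-k)+C_\varepsilon\big(1+v_f(l)-v_f(k)\big).\tag{9}$$

*Proof.* Write $f=f_1+f_2$, where $f_1$ has the frequencies at most $2^{k-m+1}$. Since $4^{v(k)}=\sum|c_j|^2\min(2^k,b_j)^2$, the hypothesis gives $\|f_2\|^2\le4^m(4^\eta-1)4^{-u(k)}$. Choose $\eta$ so that this implies $\|f_2\|\le2^{-u(k)-m}$. Then $\sigma=\|f_1'\|$ satisfies
$$2^{-u(k)-1}\le\sigma2^{-k}\le2^{-u(k)},\qquad \|f_1''\|\le2^{k-m+1}\sigma.$$

Let $\ell$ be the piecewise affine interpolant of $f_1$ on $2^{-k}\mathbb Z$. By Poincaré's inequality and (M1),
$$\|f_1'-\ell'\|_{L^2[0,1]}\le C2^{-m}\sigma,\qquad\|f-\ell\|_{L^2[0,1]}\le C2^{-u(k+m)}.$$
Apply Lemma 3 to $f_1'$. For some $\delta=\delta(\varepsilon)$ and all large $m$, we get $|\ell'|\ge\delta\sigma$ on a proportion at least $1-\varepsilon/2$ of the grid intervals. On each of these, $\ell(X)$ is uniform on an interval of length at least $\delta2^{-u(k)-1}$. By (2),
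$$d_f(k,k+m)\le\varepsilon m/2+\log(1/\delta)+C\le\varepsilon m.$$

For (9), cut $[k,l]$ into blocks of length $m$, and use (6) and the first assertion with $\varepsilon/2$. Apart from the first block and a remainder, at most $2(v(l)-v(k))/\eta$ blocks violate the hypothesis. ∎

The definition of $p$ bounds the mean of $\iota_f$ from below. We need the same bound with high probability.

**Lemma 5.** As $n\to\infty$, uniformly in $f$ and $k$,
$$\mathbb E\big(u(k+n)-u(k)-pn-\iota_f(k,k+n)\big)_+=o(n).$$

*Proof.* Fix $\varepsilon>0$. Take $m\ge1/\varepsilon$ so large that $D(m)\le(p+\varepsilon)m$ and Lemma 4 applies, with constant $\eta$. Let $R$ be a multiple of $m$ with $(2m/\eta+1)m/R\le\varepsilon$. For $R/m\le i<\lfloor n/m\rfloor$ put
$$k_i=k+im,\qquad\Delta_i=u(k_{i+1})-u(k_i),\qquad\iota_i=\iota_f(k_i,k_{i+1}).$$
By (5) and the chain rule, $\mathbb E(\sum_i\iota_i-\iota_f(k,k+n))_+\le C\varepsilon n$.

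In the definition of $\iota_i$, replace $Y$ by $\mathbb E[Y\mid X_{k_{i+1}}]$, and truncate the result at $m$. This gives an $X_{k_{i+1}}$-measurable variable $\zeta_i\in[0,m]$. By (2)–(4) and (I1), $\mathbb E|\zeta_i-\iota_i|\le C$.

The variables $\zeta_i-\mathbb E[\zeta_i\mid X_{k_i-R}]$ are orthogonal when their indices differ by more than $R/m$. Their sum therefore has $L^2$ norm $O(\sqrt{nR})$. So it suffices to show that $\sum_iT_i\le C\varepsilon n+O(R)$, where
$$T_i=\mathbb E\big(\Delta_i-pm-\mathbb E[\iota_i\mid X_{k_i-R}]\big)_+\le m .$$
We distinguish three kinds of indices.

*(a) $v(k_i+m)-v(k_i-m)\le\eta$.* Lemma 4 and (4) give $T_i\le\mathbb E(\Delta_i-\iota_i)_+\le\varepsilon m+C$.

*(b) $v(k_i)-v(k_i-R)\ge m$.* Write $f=f_1+f_2$, where $f_1$ has the frequencies below $2^{k_i-R}$. Then $\|f_1'\|\le2^{v(k_i-R)}$, so
$$N_{f_1}(2^{-h})\le2^{-m}N_f(2^{-h})\qquad(h\ge k_i).$$
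Thus $|u_{f_2}-u|\le1$ on $[k_i,k_{i+1}]$, and $N_{f_1}(2^{-k_i})\le2^{-u(k_{i+1})}$. By (2), (3) and (I1), $\mathbb E|\iota_i-\iota_{f_2}(k_i,k_{i+1})|\le C$.

The restriction of $f_2$ to any dyadic interval of level $k_i-R$, rescaled to $[0,1)$, belongs to $\mathcal P$. Hence, everywhere,
$$\mathbb E[\iota_{f_2}(k_i,k_{i+1})\mid X_{k_i-R}]\ge\Delta_i-D(m)-C.$$
Again $T_i\le\varepsilon m+C$.

*(c) The remaining indices.* Among any $R/m$ consecutive indices, let $i$ be the last one of this kind. Each earlier one gives an interval of length $2m$ inside $[k_i-R,k_i]$ on which $v$ increases by more than $\eta$. These intervals overlap at most twice, and $v(k_i)-v(k_i-R)<m$. So the group contains at most $2m/\eta+1$ such indices. Their total contribution over all groups is at most $\varepsilon n+O(R)$. ∎

## 5. Sums of nearly independent variables

Let $H_L(\mu)$ be the entropy of $\mu$ with respect to the dyadic intervals of length $2^{-L}$. A *level-$i$ component* of $\mu$ is its normalized restriction to a dyadic interval of level $i$, rescaled to $[0,1)$. The interval is chosen with probability equal to its $\mu$-measure.

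**Inverse theorem** (Hochman [Ho, Theorem 2.7]). *For every $\varepsilon>0$ and $M\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $L$. Let $\mu,\nu$ be probability measures on $[0,1]$ with $H_L(\mu*\nu)<H_L(\mu)+\delta L$. Then there are disjoint $\mathcal I,\mathcal J\subset\{1,\dots,L\}$ with $|\mathcal I\cup\mathcal J|>(1-\varepsilon)L$ such that:*

- *for $i\in\mathcal I$, a level-$i$ component of $\mu$ has $H_M>(1-\varepsilon)M$ with probability greater than $1-\varepsilon$;*
- *for $i\in\mathcal J$, a level-$i$ component of $\nu$ has $H_M<\varepsilon M$ with probability greater than $1-\varepsilon$.*

**Lemma 6.** For $0<\varepsilon<1/4$ and $M\in\mathbb N$ there is $K$ with the following property. Let $Y,Z$ be bounded real random variables, let $Y'=Y+Z$, and let $A$ take finitely many values. Let $\pi_s$ be the probability that $(Y_s,A)$ takes a value $(y,a)$ with
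$$H(Y_{s+M}\mid Y_s=y,A=a)>(1-2\varepsilon)M.$$
Then for all integers $t\le t'$,
$$H(Z_{t'}\mid Z_t,Y_{t'},A)\le7\varepsilon(t'-t)+2\sum_{t\le s<t'}\pi_s+K\big(1+I(Y_{t'};Z_{t'}\mid Y_t,A)+I(Y'_{t'};Z_{t'}\mid Y'_t,A)\big).$$

*Proof.* Take $\delta$ from the inverse theorem. Choose $L\ge3M/\varepsilon$ large, and then $\eta\in(0,1)$ small. Cut $[t,t']$ into blocks $[s,s+L]$ and a remainder shorter than $L$. Call a block *regular* if
$$I(Y_{s+L};Z_{t'}\mid Y_s,A)+I(Y'_{s+L};Z_{t'}\mid Y'_s,A)\le\eta.$$
An irregular block, or the remainder, contributes at most $L$ to the left side of the lemma. By the chain rule, these contributions are covered by the last term, with $K=L/\eta$. It remains to show that a regular block satisfies
$$H(Z_{s+L}\mid B)\le7\varepsilon L+2\sum_{i=0}^{L-1}\pi_{s+i},\qquad B=(Y_s,Z_s,A).\tag{10}$$

Given $Z_{t'}$, the variables $Y_h$ and $Y'_h$ determine each other up to two choices, for every $h\le t'$. Thus, with absolute implied constants,
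$$H(Y'_{s+L}\mid B)\le H(Y'_{s+L}\mid Y'_s,A)+1\le H(Y'_{s+L}\mid Y'_s,Z_{t'},A)+2\le H(Y_{s+L}\mid B)+O(1).$$

Let $\mu,\nu$ be the conditional laws, given $B$, of the fractional parts of $2^sY$ and $2^sZ$. Regularity gives $I(Y_{s+L};Z_{s+L}\mid B)\le\eta$. By Pinsker's inequality, the conditional joint law of these two variables is on average within $O(\sqrt\eta)$ of the product law in total variation. Both laws live on a set of $4^L$ points.

By uniform continuity of entropy, for small $\eta$ we have $\mathbb EH_L(\mu*\nu)\le H(Y'_{s+L}\mid B)+O(1)$. Therefore
$$\mathbb E[H_L(\mu*\nu)-H_L(\mu)]\le O(1).$$
The integrand is at least $-1$ by concavity. For large $L$, Markov's inequality shows that the hypothesis of the inverse theorem holds with probability at least $1-\varepsilon$.

When it holds, the inequality $H_L(\nu)\le M+\frac1M\sum_{i=1}^L(H_{i+M}(\nu)-H_i(\nu))$ gives $H_L(\nu)\le M+3\varepsilon L+|\mathcal I|$. Taking expectations,
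$$H(Z_{s+L}\mid B)\le M+4\varepsilon L+2\sum_{i=1}^L\tilde\pi_i,$$
where $\tilde\pi_i$ is the probability that the law of $Y_{s+i+M}$ given $(Y_{s+i},Z_s,A)$ has entropy greater than $(1-\varepsilon)M$.

For $i\le L-M$, regularity gives $I(Y_{s+i+M};Z_s\mid Y_{s+i},A)\le\eta$. Pinsker's inequality and continuity now give $\tilde\pi_i\le\pi_{s+i}+\varepsilon$ for small $\eta$. Bounding the last $M$ terms by $1$ proves (10). ∎

## 6. Extremal polynomials have no smoother differences

In §§6–7 we assume that $p>0$ and derive a contradiction.

For each $n$ fix $f$ and $k_0$ with $d_f(k_0,k_0+n)\ge D(n)-1$. We suppress the dependence on $n$ and write
$$k_*=k_0+n,\quad s_*=u(k_*),\quad Y=f(X),\quad A=X_{k_0},\quad \tau_0=2^{-k_0-n/10}.$$
Let $g_\tau=f(\cdot+\tau)-f\in\mathcal P$ and $u_\tau=u_{g_\tau}$, with $u_\tau=\infty$ if $g_\tau=0$. Errors $o(n)$ refer to $n\to\infty$ with the other parameters fixed. They are uniform in the scales and intervals involved.

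For $k_0\le k\le l\le k_*$ put
$$w(k,l)=u(l)-u(k)-p(l-k),$$
$$G(k,l)=H(Y_{u(l)}\mid Y_{u(k)},A),\qquad F(k,l)=I(X_l;Y_{s_*}\mid X_k).$$
Thus $F(k,l)$ measures how much the fibre of $f$ containing $X$ reveals about the digits of $X$ between $k$ and $l$.

All three quantities are additive over adjacent intervals. By (3),
$$\min(F,G)(k,l)\ge e_f(k,l)-C\ge w(k,l)-\big(D(l-k)-p(l-k)\big)-C.\tag{11}$$
On the whole interval $[k_0,k_*]$, both $F$ and $G$ are at most $e_f(k_0,k_*)=w(k_0,k_*)+o(n)$. Subtracting (11) for $[k_0,k]$ and $[l,k_*]$ shows that
$$e_f(k,l),\ F(k,l)\text{ and }G(k,l)\text{ all equal }w(k,l)+o(n).\tag{12}$$

By (9) with $\varepsilon=p/4$, there is $\kappa\in(0,p]$ such that
$$d_f(k,l)\ge\tfrac p2(l-k)\quad\Longrightarrow\quad v(l)-v(k)\ge2\kappa(l-k)-1.\tag{13}$$
From (9), (12) and $e_f\ge0$ we also get
$$p(l-k)-o(n)\le u(l)-u(k)\le(1-\kappa)(l-k)+o(n).\tag{14}$$

Given $m$, a *position block* is an interval $[k,k+m]\subset[k_0,k_*]$ with $k\in k_0+m\mathbb Z$. A *height block* is an interval $[im,(i+1)m)$ with $i\in\mathbb Z$. A family of blocks is *$\varepsilon$-sparse* if its union meets every interval $J$ in length at most $\varepsilon|J|+o(n)$.

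**Proposition 7.** Let $\varepsilon>0$, and let $m$ be sufficiently large. For large $n$ there are $\varepsilon$-sparse families of *bad* position blocks and *bad* height blocks such that every good position block $[k,k+m]$ has the following properties.

1. $u(k+m)-u(k)\le(1-\kappa)m$.
2. Suppose that $0<\tau\le\tau_0$, that $u(k)+m\le u_\tau(k)\le s_*-3m$, and that $u_\tau(k)$ lies in a good height block. Then
$$u_\tau(k+m)-u_\tau(k)\le u(k+m)-u(k)+\varepsilon m .$$

*Proof.* Put $\varepsilon_1=\min(\varepsilon/20,p/8)$ and $\varepsilon_2=\varepsilon\varepsilon_1/4$. The *range* of a position block $[k,l]$ is $[\lfloor u(k)\rfloor,\lfloor u(l)\rfloor]$. By (14), the position blocks of a fixed length whose ranges meet an interval $J$ form a consecutive run of total length at most $|J|/p+o(n)$.

*Step 1: $Y$ is rarely close to uniform.* We find $M$ such that the numbers $\pi_s$ of Lemma 6, with parameters $\varepsilon_1$ and $M$, satisfy
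$$\sum_{s\in J}\pi_s\le\varepsilon_2|J|+o(n)\qquad\text{for intervals }J\subset[\lfloor u(k_0)\rfloor,s_*-M].\tag{15}$$

Use position blocks of an auxiliary length $h$. For each one put
$$\chi=\iota(Y_{u(k+h)}\mid Y_{u(k)},A),\qquad \xi=(\chi-w(k,k+h))_+.$$
By (5) and Lemma 5, $\mathbb E(w(k,k+h)-\chi)_+\le\omega(h)h$, where $\omega(h)\to0$. Also $\mathbb E\chi=G(k,k+h)$. By (12), the sum of $\mathbb E\xi$ over a run of total length $S$ is therefore at most $\omega(h)S+o(n)$.

Take $M\ge12h/p$. The variable $\iota(Y_{s+M}\mid Y_s,A)$ is the sum of $\chi$ over the blocks with range in $[s,s+M]$, plus two end terms. Each end term involves at most $h$ binary digits of $Y$. Moreover $w(k,k+h)\le(1-p)(u(k+h)-u(k))$. Hence, summing over those blocks,
$$\mathbb E[\iota(Y_{s+M}\mid Y_s,A)\mid Y_s,A]\le(1-p)M+2h+1+\mathbb E\Big[\sum\xi\ \Big|\ Y_s,A\Big].$$
Markov's inequality gives $\pi_s\le\frac2{pM}\sum\mathbb E\xi$. A block occurs for at most $M+1$ values of $s$, so
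$$\sum_{s\in J}\pi_s\le4p^{-2}\omega(h)|J|+o(n).$$
Taking $h$ large proves (15). Fix this $M$, and let $K$ be the corresponding constant in Lemma 6.

*Step 2: coarse information on $X$ says little about fine digits of $Y$.* Now use position blocks of length $m\ge M$. For such a block $[k,k+m]$ and an integer $s$ with $\lfloor u(k)\rfloor\le s<\lfloor u(k+m)\rfloor$, put
$$\gamma_s=I(Y_{s+1};X_k\mid Y_s,A).$$
By the chain rule and (3), the sum of these numbers for one block is at most
$$G(k,k+m)-e_f(k,k+m)+C\le G(k,k+m)-w(k,k+m)+D(m)-pm+C.$$
Sum over a run and use (12). For $m$ large in terms of $K$,
$$K\sum_{s\in J}\gamma_s\le\varepsilon_2|J|+o(n).\tag{16}$$
We set $\pi_s$ and $\gamma_s$ to zero outside the ranges considered above.

*Step 3: the bad blocks.* Call the height block $[im,(i+1)m)$ bad if
$$\sum_{im\le s<(i+2)m}(\pi_s+K\gamma_s)>\varepsilon_1m.$$
By (15) and (16), these blocks are $\varepsilon$-sparse.

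Call a position block bad if $F>w+\varepsilon_1m$ on it. By (11), for large $m$ we have $F-w\ge-\varepsilon_2m$ on every block. By (12), $F-w$ sums to $o(n)$ over every run. So these blocks are also $\varepsilon$-sparse.

On a good position block, (11) gives $d_f\ge pm-\varepsilon_1m-C\ge pm/2$. Property 1 follows from (13).

*Step 4: property 2.* Put
$$Z=g_\tau(X),\quad Y'=Y+Z=f(X+\tau),\quad t=\lfloor u_\tau(k)\rfloor,\quad t'=\lfloor u_\tau(k+m)\rfloor.$$
Then $\lfloor u(k+m)\rfloor\le t\le t'\le t+m\le s_*-2m$. By (3), both $H(Z_t\mid X_k)$ and $H(Z_{t'}\mid X_{k+m})$ are at most $C$.

We first bound the entropy of $Z$ on the fibres of $f$ from below. The definition of $D(m)$ applies to $g_\tau$, so
$$\begin{aligned}H(Z_{t'}\mid Z_t,Y_{t'},A)&\ge H(Z_{t'}\mid X_k)-I(Z_{t'};Y_{s_*}\mid X_k)-C\\&\ge u_\tau(k+m)-u_\tau(k)-D(m)-F(k,k+m)-C.\end{aligned}\tag{17}$$

Next we bound it from above. For $s\ge t$, the number $\gamma_s$ is defined using a block that starts at or after $k+m$. Therefore
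$$I(Y_{t'};X_{k+m}\mid Y_t,A)\le\sum_{t\le s<t'}\gamma_s.\tag{18}$$

The same inequality holds for $Y'$, up to an additive constant. To see this, let $X'=X+\tau\bmod1$. It is uniform, so (18) holds for $X'$, $f(X')$ and $X'_{k_0}$. Outside an event of probability at most $2^{-n/10}$, we have $f(X')=Y'$ and $X'_{k_0}=A$. Also $X_{k+m}$ and $X'_{k+m}$ determine each other up to two choices. Write the mutual information as a difference of two conditional entropies, each at most $m$, and condition on the indicator of the exceptional event. The substitutions then change each entropy by $O(1+m2^{-n/10})$.

In both inequalities we may replace $X_{k+m}$ by $Z_{t'}$ at a further cost $C$. Since $t$ lies in a good height block, Lemma 6 yields
$$H(Z_{t'}\mid Z_t,Y_{t'},A)\le9\varepsilon_1m+CK.$$
Combine this with (17) and $F\le w+\varepsilon_1m$ to get
$$u_\tau(k+m)-u_\tau(k)\le u(k+m)-u(k)+10\varepsilon_1m+(D(m)-pm)+C(K+1).$$
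Property 2 follows for large $m$. ∎

## 7. A smoother difference exists

We now prove Theorem 2 by contradicting Proposition 7. Only that proposition and (14) are used.

### Step 1: a covering estimate

On $[0,\tau_0]$ define pseudometrics
$$\rho_k(\tau,\tau')=2^{-u_{|\tau-\tau'|}(k)}=\Big(\sum_j|c_j|^2|e^{ib_j\tau}-e^{ib_j\tau'}|^2\min(1,b_j2^{-k})^2\Big)^{1/2}.$$
Let $2^{V(k,s)}$ be the least number of sets of $\rho_k$-diameter at most $2^{-s}$ that cover $[0,\tau_0]$.

Put $r=\lceil12/\kappa\rceil$. Apply Proposition 7 with $\varepsilon=\kappa/(20r)$ and a large $m>2/\kappa$. Since $\rho_k\le2^{1-u(k)}$ and $\rho_k\le2\rho_{k+1}$, we always have
$$V(k,u(k)-1)=0,\qquad V(k,s-rm)\le V(k+rm,s).\tag{19}$$

Consider pairs $(k,s)$ with $k\in k_0+m\mathbb Z$, $k_0+rm\le k\le k_*-m$ and $s\le s_*$. Call such a pair *good* if all position blocks in $[k-rm,k+m]$ are good, and all height blocks meeting $[s-rm,s]$ are good. We claim that there is $B=B(q,r,m)\ge1$ such that
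$$V(k,s-3m)\le V(k+rm,s)+B\qquad\text{for good }(k,s).\tag{20}$$

Take a set of $\rho_{k+rm}$-diameter at most $2^{-s}$. On it, consider the vector with coordinates $c_je^{ib_j\tau}$, for $2^{k-rm}\le b_j<2^{k+rm}$. This vector has $O(rm)$ coordinates and ranges over a set of diameter at most $2^{2rm-s}$. So we can divide our set into at most $2^B$ pieces, on each of which the vector has diameter at most $2^{-s}$.

Let $\tau$ be the distance between two points of one piece. It suffices to show that $u_\tau(k)\ge s-3m$. Suppose not. Then
$$s-rm\le u_\tau(k)<s-3m.$$
Write $g_\tau=g_1+g_2$, where $g_1$ has the frequencies below $2^{k-rm}$. By construction,
$$\|g_2\|\le2^{1-s}\le2^{-m-u_\tau(k)}.$$
Since $N_{g_1}(2^{-k-m})=2^{-m}N_{g_1}(2^{-k})$, it follows that
$$u_\tau(k+m)-u_\tau(k)\ge m-1.\tag{21}$$
It also follows that
$$2^{-u_\tau(k)-1}\le N_{g_1}(2^{-k})\le2^{1-rm-u(k-rm)}.$$
Using property 1 on the $r$ blocks preceding $k$, we obtain
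$$u_\tau(k)\ge u(k-rm)+rm-2\ge u(k)+\kappa rm-2\ge u(k)+m.$$
So property 2 applies. Together with (21) and property 1, it gives $m-1\le(1-\kappa+\varepsilon)m$. This is false, and (20) is proved.

### Step 2: an almost period

Choose $l\in k_0+m\mathbb Z$ with $l=k_0+n/2+O(1)$. Let $S$ be the largest multiple of $rm$ not exceeding $n/(10B)$, and put $k_2=l-S$.

Start at $(l,u(l)-1)$, where $V=0$. From $(k+rm,s)$, move to $(k,s-3m)$ if $(k,s)$ is good, and to $(k,s-rm)$ otherwise. Stop when the first coordinate is $k_2$. By (19) and (20), the final point $(k_2,s_2)$ satisfies $V(k_2,s_2)\le n/10$.

A bad position block spoils at most two moves. So does a bad height block, since $s$ drops by $rm$ after each spoiled move. Both coordinates range over intervals of length at most $S$. By sparseness, at most $4\varepsilon S/m+o(n)$ moves are spoiled. The total drop in $s$ is thus at most
$$3S/r+4\varepsilon rS+o(n)\le\kappa S/2+o(n).$$
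By (14), $u(l)-u(k_2)\ge\kappa S-o(n)$. So for large $n$,
$$s_2\ge u(k_2)+cn,\qquad c=\kappa/(30B).$$

One set in the corresponding cover has outer Lebesgue measure at least $\tau_02^{-n/10}$. Taking two distant points of it, we obtain $\tau$ with
$$2^{-k_0-n/5-1}\le\tau\le\tau_0,\qquad u_\tau(k_2)-u(k_2)\ge cn.\tag{22}$$

### Step 3: at its own scale, $\tau$ is not an almost period

Put $k_1=\lceil\log(1/\tau)\rceil$. Then $k_0+n/10\le k_1\le k_0+n/5+2<k_2$. Let $a=\lfloor cn/20\rfloor$, and consider the sum defining $N_f(2^{a-k_1})^2=4^{-u(k_1-a)}$.

Frequencies above $2^{k_1}$ contribute at most $4^{-u(k_1)}$. Frequencies below $2^{k_1-2a}$ contribute at most $4^{-a-u(k_1-2a)}$. By the two inequalities in (14), both are exponentially small fractions of the sum. Hence
$$\sum_{2^{k_1-2a}\le b_j\le2^{k_1}}|c_j|^2\ge\tfrac12\,4^{-u(k_1)}.$$
For these frequencies, $2^{-2a}\le b_j\tau\le2$. So $|e^{ib_j\tau}-1|\ge2^{-2a-1}$, and also $b_j2^{-k_1}\ge2^{-2a}$. Therefore
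$$u_\tau(k_1)-u(k_1)\le4a+2<cn/2.\tag{23}$$

### Step 4: the contradiction

The function $\varphi=u_\tau-u$ is 1-Lipschitz. By (22) and (23), there is a subinterval of $[k_1,k_2]$ along which $\varphi$ goes from $cn/2$ to $cn$ and stays between these values.

Apply Proposition 7 again, now with $\varepsilon=c/20$ and a new $m$. By (14), for large $n$ we have $u(k)+m\le u_\tau(k)\le s_*-3m$ throughout this subinterval. We add up the increments of $\varphi$ over the position blocks $[k,k+m]$ that it contains.

- Bad position blocks contribute at most $\varepsilon n+o(n)$.
- Blocks for which $u_\tau(k)$ lies in a bad height block contribute at most $2\varepsilon n+o(n)$. Indeed, the intervals $[u_\tau(k),u_\tau(k+m)]$ have disjoint interiors. They lie in the union of the bad height blocks and their successors, and also in $[u(k_0),s_*]$, which has length at most $n$.
- All other blocks contribute at most $\varepsilon n$ in total, by property 2.

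Thus $cn/2\le4\varepsilon n+o(n)=cn/5+o(n)$, which is impossible. Hence $p=0$, and Theorem 2 is proved. ∎

## 8. Proof of Theorem 1

An affine change of $x$ and the removal of finitely many terms change the graph by a bi-Lipschitz map. They change $N(r)$ by a bounded factor for small $r$. So we may assume that the interval is $[0,1]$, that $b_1\ge1$, and that $\beta<1$. Constants may now depend on $W$.

By lacunarity,
$$N(r)\le\sum_j|a_j|\min(1,b_jr)\le Cr^\beta .$$
So $W$ is $\beta$-Hölder. Since $N(r)\ge|a_1|r$ for $r\le1$, we have $\beta\le\alpha\le1$.

### Upper bound

Apply Cauchy–Schwarz to the $O(\log(1/r))$ frequencies below $r^{-1/\beta}$, and use the decay assumption for the rest. The oscillation of $W$ on an interval of length $r$ is then at most $C(N(r)\sqrt{\log(1/r)}+r)$. So $\Gamma$ is covered by
$$Cr^{-2}\big(N(r)\sqrt{\log(1/r)}+r\big)$$
squares of side $r$. Hence $\dim_H\Gamma\le\underline{\dim}_B\Gamma\le2-\alpha$.

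### Lower bound at one scale

We may assume $\alpha<1$. Fix an integer $R\ge2/\beta$ so large that $\delta=1/R$ satisfies $\alpha+4\delta<1$.

For large $k$ put $h=\lceil\delta k\rceil$ and $s=k-h$. Let $f$ be the part of $W$ with frequencies in $[2^h,2^{Rk}]$. The lower frequencies form a function with Lipschitz constant $O(2^h)$. The coefficients of the higher frequencies have absolute sum $O(2^{-2k})$.

It follows that $W-f$ oscillates by $O(2^{-s})$ on each interval of level $k$, and that $N_f(2^{-k})\ge N(2^{-k})-O(2^{-s})$. For large $k$, therefore,
$$u_f(k)\le(\alpha+\delta)k\le s\le u_f(Rk).$$

Condition on any dyadic interval of level $h$. The rescaled restriction of $f$ belongs to $\mathcal P$. Apply Theorem 2 between levels $k$ and $Rk$, and discard the digits of $f(X)$ beyond $s$. This gives
$$H(f(X)_s\mid X_k)\ge s-u_f(k)-o(k).$$
Together with (4), it yields
$$\mathbb E\,\big|\iota(f(X)_s\mid X_k)-(s-u_f(k))\big|=o(k),$$
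uniformly in the conditioning interval. By (I1), the same holds with $f(X)$ replaced by $\widehat W=W(2^{-Rk}X_{Rk})$.

Consequently the event
$$E_k=\{\iota(\widehat W_s\mid X_k)<(1-\alpha-3\delta)k\}$$
is determined by $X_{Rk}$, and
$$\sup\,\mathbb P(E_k\mid X_{\lceil\delta k\rceil})\to0\qquad(k\to\infty).\tag{24}$$

Let $Q$ be a dyadic square of side $2^{-k}$. If $(X,W(X))\in Q$, then $X_k$ is determined and $\widehat W_s$ takes one of $O(1)$ values. By the definition of $E_k$, the set $\{x\notin E_k:(x,W(x))\in Q\}$ is covered by dyadic intervals of level $Rk$ with total length at most
$$C\,2^{-(2-\alpha-3\delta)k}.\tag{25}$$

### A measure avoiding the exceptional sets

Put $n_i=R^{2i}$ and
$$\mathcal K_i=\{jR^{2i-2}:j\in\mathbb Z,\ R\le j\le R^3\},\qquad U_i=\bigcup_{k\in\mathcal K_i}E_k.$$
The event $U_i$ is determined by $X_{n_{i+1}}$. By (24), there is $i_0$ such that $\mathbb P(U_i\mid X_{n_{i-1}})\le1/16$ everywhere, for all $i\ge i_0$.

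Call a dyadic interval $J$ of level $n_i$ *admissible* if $\mathbb P(U_i\mid X\in J)\le1/4$. An admissible interval of level $n_{i_0}$ exists.

Consider the subintervals of level $n_{i+1}$ of an admissible interval of level $n_i$. At most a quarter of them lie in $U_i$. By Markov's inequality applied to $U_{i+1}$, at most a quarter are inadmissible. Keep the others, which are at least half, and divide the mass equally among them.

Starting from one admissible interval and iterating, we obtain a nonatomic probability measure $\nu$. It gives zero mass to every $U_i$ with $i\ge i_0$. It also satisfies $\nu(J)\le C2^i|J|$ for intervals $J$ of level $n_{i+1}$, where $C$ now depends on $R$ as well.

Let $\tilde\nu$ be the lift of $\nu$ to $\Gamma$. For $k\in\mathcal K_i$ we have $2^i\le k$ and $Rk\le n_{i+1}$. So (25) gives
$$\tilde\nu(Q)\le Ck\,2^{-(2-\alpha-3\delta)k}$$
for every dyadic square $Q$ of side $2^{-k}$. Consecutive elements of $\bigcup_i\mathcal K_i$ have ratio at most $1+\delta$. The mass distribution principle gives
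$$\dim_H\Gamma\ge\frac{2-\alpha-3\delta}{1+\delta}.$$
Letting $R\to\infty$ completes the proof. ∎
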